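\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{proposition}{PROPOSITION}[section]
\newtheorem{lemma}{LEMMA}[section]
\newtheorem{remark}{REMARK}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\ts}{\tilde\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\begin{document}

\begin{center}
{\large\bf A Reduction Method for the Ginzburg--Landau Equation\\ and Nonplanar Minimizers in Dimension Eight}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that, for every $n\ge 8$, the Ginzburg--Landau energy of maps from $\R^n$ to $\C$ has an entire minimizer which is neither a constant nor a planar vortex. A variant of a reduction of Pacella and Srikanth turns a flat vortex of a weighted equation in $\R^{m+1}$ into a solution in $\C^m$ which vanishes on the cone $x_1^2+\dots+x_m^2=0$. For $m=4$ this solution minimizes the energy outside a ball, and we obtain an entire minimizer asymptotic to it. For $m=3$ its Morse index is infinite.
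\end{abstract}

\noindent{\bf AMS Classification:} 35Q56, 35J61, 35B08, 49Q05

\section{Introduction}

In this paper we construct new entire minimizers for the Ginzburg--Landau equation
\begin{equation}\label{GL}
-\Delta u=(1-|u|^2)u,\qquad u:\R^n\to\C .
\end{equation}
A solution $u$ is a \emph{minimizer} if $E(u+v;\Omega)\ge E(u;\Omega)$ for all bounded open sets $\Omega$ and all $v\in C_c^\infty(\Omega;\C)$, where
$$E(u;\Omega)=\int_\Omega \frac12|\na u|^2+\frac14(1-|u|^2)^2 .$$
The classical examples are the constants of modulus one and the \emph{planar vortices}. The latter are obtained, by isometries of $\R^n$ and $\C$, from the degree one solution $U(y)=F(|y|)\,y/|y|$, $y\in\R^2$, regarded as a function of two of the $n$ variables. The Bernstein problem for \eqref{GL} asks whether there are any others.

We approach it by reducing \eqref{GL}, for $n=2m$ and $m\ge2$, to
\begin{equation}\label{red}
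-\Delta V=\frac{(1-|V|^2)V}{2|z|},\qquad z=(\zeta,z')\in\C\times\R^{m-1}.
\end{equation}
More precisely, we write $x=x'+ix''\in\C^m=\R^{2m}$, with $x',x''\in\R^m$, and set
$$\zeta(x)=\frac12\sum_{j=1}^m x_j^2,\qquad \eta(x)=\big(|x'|^2|x''|^2-(x'\cdot x'')^2\big)^{1/2},\qquad \cC=\{\zeta(x)=0\}.$$
The \emph{lift} of a function $V=V(\zeta,|z'|)$ is $u(x)=V(\zeta(x),\eta(x))$. A vortex along the flat subspace $\{\zeta=0\}$ of $\R^{m+1}$ lifts to a vortex along the cone $\cC$, which is singular at the origin only. Throughout we use the notation
$$N=|x|^2=2|z|,\qquad \rho=|\zeta|,\qquad d=\rho/\sqrt N .$$
Our first result is the following.

\begin{theorem}\label{T1}
For every $m\ge2$, equation \eqref{GL} has a smooth solution $u=f\zeta/\rho$ in $\R^{2m}$, which is the lift of a solution of \eqref{red}. It vanishes on $\cC$, satisfies $0<f<1$ elsewhere, and
\begin{equation}\label{est}
|f-F(d)|\le \frac{C}{N+\rho^2}.
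\end{equation}
\end{theorem}

The idea of the reduction comes from Pacella and Srikanth \cite{PS}, who were in turn inspired by the use of the Hopf map in \cite{RS}. They identify solutions in $\R^{2m}$ which depend only on $|x'|$ and $|x''|$ with axially symmetric solutions of an equation in $\R^{m+1}$ with weight $1/(2|z|)$, and thereby lift concentration at points to concentration on spheres. In our coordinates their functions are those which depend only on ${\rm Re}\,\zeta$ and $({\rm Im}\,\zeta)^2+\eta^2$. We keep only the diagonal action of $O(m)$. This frees the rotations of the $\zeta$-plane, which can then act on the phase of $u$.

As an application we answer the Bernstein problem in all dimensions $n\ge8$.

\begin{theorem}\label{T2}
Let $m=4$ and let $u$ be given by Theorem \ref{T1}. There is a minimizer $w$ of \eqref{GL} in $\R^8$ such that
\begin{equation}\label{close}
\int_{\R^8}\frac{|w-u|^2}{|x|^2}\,dx<\infty,\qquad
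\lim_{R\to\infty}\frac{E(w;B_R)}{R^6\log R}=2\pi\omega_6 ,
\end{equation}
where $\omega_6$ is the volume of the unit ball of $\R^6$. It is not invariant under the translations along any line. Consequently, for every $n\ge8$ there is a minimizer in $\R^n$ which is neither a constant nor a planar vortex.
\end{theorem}

\begin{remark}
For a planar vortex in $\R^8$ the limit in \eqref{close} is $\pi\omega_6$. So $w$ has the same order of energy growth, with twice the density.
\end{remark}

To the best of our knowledge, no such minimizer was known in any dimension. For $n=2$ there is none, by the results of Shafrir \cite{Sh}, Sandier \cite{S} and Mironescu \cite{M}. For $n=3$, Sandier and Shafrir \cite{SS} proved that a minimizer with $\liminf E(u;B_R)/(R\log R)<2\pi$ is constant. Nonplanar solutions with helical vortices were found in \cite{DDMR}, but not as minimizers. Lin and Rivi\`ere \cite{LR} showed that rescaled minimizers concentrate on area minimizing currents of codimension two, and $\cC$ is such a current. This does not give a nonplanar entire minimizer, since a singularity may be smoothed out at a scale much larger than the vortex core.

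The real valued problem is better understood. Its minimizers are one dimensional for $n\le7$ by a theorem of Savin \cite{Sa}, while other minimizers were constructed in \cite{DKW} for $n\ge9$ and in \cite{LWW} for $n\ge8$. Very recently Lee and Sarnataro \cite{LS} proved that the saddle solution of Cabr\'e and Terra \cite{CT} is a minimizer for $2m\ge8$. Sign changing real solutions are not minimizers among complex valued maps, and the comparison principle of the scalar theory is not available for \eqref{GL}.

We replace it by an energy inequality, whose validity depends on the dimension.

\begin{theorem}\label{T3}
Let $u$ be given by Theorem \ref{T1}.

\noindent(i) If $m=4$, there is $C>0$ such that, for all bounded open $\Omega\subset\R^8$ and $v\in C_c^\infty(\Omega;\C)$,
\begin{equation}\label{main}
E(u+v;\Omega)-E(u;\Omega)\ge\frac1{16}\int\frac{|v|^2}{|x|^2}-C\int\frac{|v|^2}{|x|^4}.
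\end{equation}
In particular $u$ minimizes the energy outside a ball.

\noindent(ii) If $m=3$, then $u$ is unstable outside every compact set, so its Morse index is infinite.
\end{theorem}

To prove (i) we restrict $u$ to complex lines on which $\zeta$ is an affine function. On each of them $u$ is close to a planar vortex. We apply a perturbed form of the minimality of $U$ on each line and then average. The average leaves unused a fraction of the gradient along the level sets of $\zeta$, and a Hardy inequality in the reduced variable $\eta$ absorbs the errors. The slicing is modelled on the proofs of minimality for complex varieties \cite{Fe} and for cones \cite{La}. The expansion \eqref{I} below is the one used in \cite{INSZ}, and the minimality of $U$ was used as a comparison tool, for the vortex in a disc, in \cite{CLWY}.

We do not prove that $w=u$, and we leave open the existence of nonplanar minimizers for $3\le n\le7$.

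The paper has four more sections. Section 2 collects known facts on the planar vortex. Section 3 contains the reduction and the proof of Theorem \ref{T1}. In Section 4 we establish the perturbed planar inequality, and in Section 5 we prove Theorems \ref{T2} and \ref{T3}.

\section{Minimality and rigidity of the planar vortex}

For complex numbers we write $u\cdot v={\rm Re}(u\bar v)$. If $u$ solves \eqref{GL} and $v$ has compact support in $\Omega$, then $2E(u+v;\Omega)-2E(u;\Omega)$ equals
\begin{equation}\label{I}
I_u(v)=\int|\na v|^2-(1-|u|^2)|v|^2+\frac12\big(|u+v|^2-|u|^2\big)^2 .
\end{equation}
The second variation is $Q_u(v)=\int|\na v|^2-(1-|u|^2)|v|^2+2(u\cdot v)^2$.

The profile $F$ is the increasing solution, with $F(0)=0$ and $F(\infty)=1$, of
\begin{equation}\label{ode}
r(rF')'=F\,(1-H),\qquad H(r):=r^2(1-F^2(r)).
\end{equation}
It is smooth, $F'(0)>0$, and $F=1-\frac1{2r^2}+O(r^{-4})$, $F'=r^{-3}+O(r^{-5})$ as $r\to\infty$ (see \cite{CEQ,HH}). Hence $1-F^2$ is comparable to $(1+r^2)^{-1}$, and for all $r>0$
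\begin{equation}\label{F}
|rF'|+|r(rF')'|\le CF(1-F^2),\qquad F'\le Cr^{-3},\qquad |H'|\le C\min\{r,r^{-3}\}.
\end{equation}
We shall use the following results.

\begin{theorem}\label{known}
(i) {\rm(\cite{Sh,S,M})} $U$ is a minimizer in $\R^2$. Thus $I_U\ge0$ on $H^1(\R^2;\C)$.

\noindent(ii) {\rm(\cite{M})} A solution $w$ of \eqref{GL} in $\R^2$ with $\int(1-|w|^2)^2<\infty$ and degree one at infinity has the form $e^{i\alpha}U(\cdot-\xi)$.

\noindent(iii) {\rm(\cite{DFK})} If $\phi\in H^1(\R^2;\C)$ and $Q_U(\phi)=0$, then $\phi$ is a real linear combination of $\partial_1U$ and $\partial_2U$.
\end{theorem}

\begin{remark}\label{L2}
The function $e^{i\alpha}U(\cdot-\xi)-U$ and the combinations of $\partial_1U,\partial_2U$ are not in $L^2(\R^2)$ unless they vanish identically. Indeed, outside a small sector around a line they decay no faster than $1/|y|$.
\end{remark}

Minimality also controls the potential energy of a competitor.

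\begin{lemma}\label{pot}
If $v\in H^1(\R^2;\C)$ has compact support and $0<\alpha<1$, then
$$I_U(v)\ge\frac{1-\alpha^2}{2}\int(1-|U+v|^2)^2-2\pi\log\frac1\alpha .$$
\end{lemma}

\begin{proof}
Let $w=U+v$ and $\tilde v=w(\cdot/\alpha)-U$. At infinity $\tilde v=O(|y|^{-2})$ and $\na\tilde v=O(|y|^{-3})$. Therefore
$$0\le I_U(\tilde v)=2\lim_{R\to\infty}\big[E(w(\cdot/\alpha);B_R)-E(U;B_R)\big].$$
Now $E(w(\cdot/\alpha);B_R)=E(w;B_{R/\alpha})-\frac{1-\alpha^2}4\int_{B_{R/\alpha}}(1-|w|^2)^2$, and $E(U;B_{R/\alpha}\setminus B_R)$ tends to $\pi\log(1/\alpha)$.
\end{proof}

\section{Reduction and proof of Theorem \ref{T1}}

\begin{lemma}\label{lift}
Let $u$ be the lift of a smooth function $V=V(\zeta,|z'|)$. Then, for some $c_m>0$,
$$\Delta u=2|z|\Delta V,\qquad |\na u|^2=2|z||\na V|^2,\qquad \int u\,dx=c_m\int V\frac{dz}{2|z|},$$
the last identity holding when $V$ has compact support.
\end{lemma}

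\begin{proof}
Since $\zeta$ is holomorphic, its real and imaginary parts are harmonic, with orthogonal gradients of length $\sqrt N$. Also $x\cdot\na\zeta=2\zeta$. From $\eta^2=N^2/4-\rho^2$ we get $\eta\na\eta=\frac N2x-\rho\na\rho$, and then
\begin{equation}\label{eta}
\na\eta\cdot\na\zeta=0,\qquad |\na\eta|^2=N,\qquad \dv(\eta\na\eta)=(m-1)N .
\end{equation}
Thus $\Delta u=N\big(\Delta_\zeta V+V_{\eta\eta}+\frac{m-2}{\eta}V_\eta\big)$, and the first two identities follow. The level sets of $(\zeta,\eta)$ are the orbits of $O(m)$. Their volume is a constant times $\sqrt N\eta^{m-2}$, as one sees after multiplying $x$ by a phase so that $x'\perp x''$. The Jacobian of $(\zeta,\eta)$ is $N^{3/2}$, so the coarea formula gives the third identity.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T1}.}
A map $V=f\zeta/\rho$, with $f=f(\rho,|z'|)$ real, solves \eqref{red} in $\{\rho>0\}$ if
$$\mathcal N(f):=2|z|\Big(-\Delta f+\frac f{\rho^2}\Big)-(1-f^2)f=0 .$$
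Let $r=\rho\,g(N)$ with $g>0$, and put $k=Ng'/g$. In $\R^{m+1}$ we have
$$|\na\log r|^2=\frac1{\rho^2}+\frac{2k+k^2}{|z|^2},\qquad \Delta\log r=\frac{(m-1)k+Nk'}{|z|^2}.$$
By \eqref{ode} and \eqref{F} it follows that
$$\Big|\mathcal N(F(r))-(Ng^2-1)F(1-F^2)\Big|\le\frac CN\big(|k|+k^2+|Nk'|\big)F(1-F^2).$$
Let $M$ be a large constant. For $g=(N+M)^{-1/2}$ we have $Ng^2-1=-M/(N+M)$ and $|k|+k^2+|Nk'|\le 2N/(N+M)$. So $F(r)$ is a subsolution. For $g=N^{-1/2}e^{M/N}$ we have
$$Ng^2-1\ge\frac MN\Big(1+\frac MN\Big)^2,\qquad |k|+k^2+|Nk'|\le2\Big(1+\frac MN\Big)^2 .$$
So $F(r)$ is a supersolution.

We apply monotone iteration in $\{|z|<j,\ \rho>1/j\}$, which preserves the symmetry, and let $j\to\infty$. This gives a solution of $\mathcal N(f)=0$ in $\{\rho>0\}$ with
\begin{equation}\label{bar}
F\big(\rho/\sqrt{N+M}\big)\le f\le F\big(d\,e^{M/N}\big).
\end{equation}
By Lemma \ref{lift} the lift $u$ of $V$ is a bounded solution of \eqref{GL} outside $\cC$. The cone has codimension two, hence zero capacity, so $u$ extends to a smooth solution in $\R^{2m}$. For the same reason $V$ is smooth in $\R^{m+1}\setminus\{0\}$. By \eqref{bar}, $u=0$ on $\cC$.

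For $N\ge M$, \eqref{bar} and \eqref{F} give $|f-F(d)|\le C/(N(1+d^2))$, which is \eqref{est}. For $N\le M$ the estimate is trivial. \hfill$\Box$

\medskip
For a function $v$ on $\R^{2m}$, with no symmetry, we denote by $\na'v$ the part of its gradient which is tangent to the level sets of $\zeta$.

\begin{lemma}\label{hardy}
If $m\ge4$, then $\displaystyle (m-3)^2\int\frac{|v|^2}{N}\le\int|\na'v|^2$ for all $v\in C_c^\infty(\R^{2m};\C)$.
\end{lemma}

\begin{proof}
The field $Y=2\eta\na\eta/N^2$ is smooth outside the origin. By \eqref{eta} and $\eta\le N/2$, it is tangent to the level sets of $\zeta$, it satisfies $|Y|\le N^{-1/2}$, and
$$\dv Y=\frac{2(m-1)}N-\frac{16\eta^2}{N^3}\ge\frac{2(m-3)}N .$$
Multiply by $|v|^2$, integrate by parts and use the Cauchy--Schwarz inequality.
\end{proof}

\section{A perturbed inequality in the plane}

We show that $I_U$ remains nonnegative when we lose a fixed part of the potential far from the core, provided that we gain an arbitrarily small part of the gradient and of a Hardy term. For $\La\ge2$ and $r=|y|$ we set
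\begin{equation}\label{weights}
\si=\frac{r^2}{\La^2+r^2},\qquad \ts=\frac{1+r^2}{\La^2+r^2},\qquad a=\max\Big\{\frac1{26},\,1-3\ts\Big\}.
\end{equation}

\begin{proposition}\label{planar}
Let $0<\delta\le1\le K$, and put
$$b=1+\delta\si,\qquad \omega=\frac\delta{\La^2+r^2}-\frac K{\La^2(1+r^2)} .$$
There is $\La_0=\La_0(\delta,K)\ge2$ such that, for $\La\ge\La_0$ and $v\in C_c^\infty(\R^2;\C)$,
$$J(v):=\int b|\na v|^2-(1-F^2-\omega)|v|^2+\frac a2W^2\ \ge0,\qquad W=2U\cdot v+|v|^2 .$$
\end{proposition}

\begin{proof}
Suppose not. Then there are $\La_j\to\infty$ and $R_j\to\infty$ such that $J$ takes negative values on $H^1_0(B_{R_j})$. Since $a\ge1/26$, it has a minimizer $v_j$ there, which we extend by zero. We take $j$ large, omit it from the notation, and write $w=U+v$. Constants depend only on $\delta$ and $K$. We have
\begin{equation}\label{EL}
-\dv(b\na v)-(1-F^2-\omega)v+aWw=0\quad\text{in }B_R,
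\end{equation}
with $|\omega|\le C/(\La^2+r^2)$ and $|\na a|+|\na b|\le C/r$. Since $Ww\cdot v\ge|v|^4/2$ for large $|v|$, the maximum principle gives $|v|\le C$. Hence $|W|\le C|v|$.

If $r$ and $\La$ exceed $r_0=(4K/\delta)^{1/2}$, then $\omega\ge\frac\delta2(\La^2+r^2)^{-1}$. Therefore
\begin{equation}\label{Jlow}
0>J(v)\ge I_U(v)+\frac\delta2G-\frac12\int(1-a)W^2-\frac K{\La^2}\int_{B_{r_0}}|v|^2,
\end{equation}
where
$$G=\int\frac{r^2|\na v|^2+|v|^2}{\La^2+r^2}=\int\si\Big(|\na v|^2+\frac{|v|^2}{r^2}\Big).$$

\emph{Step 1: $\int W^2\le C_1$, with $C_1$ independent of $j$.}
Use Lemma \ref{pot} with $\alpha^2=1/52$ in \eqref{Jlow}. Since $1-a\le50/52$, we get $51\int(1-|w|^2)^2\le50\int W^2+C$. The claim follows, because $W=(1-F^2)-(1-|w|^2)$ and $1-F^2\in L^2$.

\emph{Step 2.} Let $A_t=\{t<r<2t\}$, $A_t'=\{t/2<r<4t\}$ and $A_t^*=\{t/4<r<8t\}$. We claim that for each $\ep\in(0,1)$ there is $r_1\ge r_0$, independent of $j$, such that
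\begin{equation}\label{ann}
\int_{A_t}W^2\le\ep\int_{A_t^*}\Big(|\na v|^2+\frac{|v|^2}{r^2}+W^2\Big)\qquad\text{for }t\ge r_1 .
\end{equation}
Put $\ep'=\ep/208$, and suppose first that $|W|>\ep'$ at some point of $A_t'$. By Step 1 it is enough to show that $\int_{A_t^*}|\na v|^2\ge C_1/\ep$ if $t$ is large. If this fails along a sequence $t\to\infty$, we translate those points to the origin. Along a subsequence, the translates of $a$ and $b$ converge locally to positive constants, those of $U$ to a constant of modulus one, and those of $1-F^2-\omega$ to zero. By \eqref{EL} and elliptic estimates, the translates of $w$ converge to a solution of
$$-\Delta w_\infty=c\,(1-|w_\infty|^2)w_\infty,\qquad c>0,\qquad |w_\infty(0)|\ne1 .$$
Its domain is the plane or a half-plane, and in the second case $w_\infty$ is a constant of modulus one on the boundary. Moreover $e_\infty=|\na w_\infty|^2+(1-|w_\infty|^2)^2$ is integrable. We apply the Pohozaev identity in discs $B_L$, centred on the boundary in the second case. The straight boundary gives no contribution, so
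$$\int_{B_L}(1-|w_\infty|^2)^2\le CL\int_{\partial B_L}e_\infty .$$
The right side tends to zero along a sequence $L\to\infty$. Hence $|w_\infty|\equiv1$, a contradiction.

Suppose now that $|W|\le\ep'$ in $A_t'$. Then $|w|^2\ge1/2$ there, for $t$ large. We have
$$\tfrac12\Delta W=w\cdot\Delta v+v\cdot\Delta U+|\na v|^2+2\na U\cdot\na v,$$
so \eqref{EL} gives, in $A_t'\cap B_R$,
$$-\frac12\Delta W+\frac ab|w|^2W=-|\na v|^2+O\Big(\frac{|\na v|}r+\frac{|v|}{r^2}\Big).$$
Multiply by $\chi^2W$, where $\chi\in C_c^\infty(A_t')$, $0\le\chi\le1$, $\chi=1$ on $A_t$ and $|\na\chi|\le C/t$. Since $W=0$ on $\partial B_R$ and $a|w|^2/b\ge1/104$, we obtain
$$\frac1{104}\int_{A_t}W^2\le\Big(\ep'+\frac Ct\Big)\int_{A_t'}\Big(|\na v|^2+\frac{|v|^2}{r^2}+W^2\Big).$$
This proves \eqref{ann}.

\emph{Step 3.} The ratio of any two values of $\si$ on $A_t^*$ is bounded by an absolute constant. Multiply \eqref{ann} by $\si(t)$ and sum over $t=2^kr_1$, $k\ge0$. With an absolute constant $C_0$ we get
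$$\int_{r>r_1}\si W^2\le C_0\,\ep\Big(G+\int\si W^2\Big).$$
Also $1-a\le6\si$ for $r\ge1$, while $\si$ and $1-a$ are at most $C\La^{-2}$ in $B_{r_1}$. Fixing $\ep$ small in terms of $\delta$, we deduce
$$\frac12\int(1-a)W^2\le\frac\delta4G+\frac C{\La^2}\int_{B_{r_1}}|v|^2 .$$
Since $I_U(v)\ge0$, \eqref{Jlow} now gives
\begin{equation}\label{conc}
\int\frac{r^2|\na v_j|^2+|v_j|^2}{1+r^2/\La_j^2}\le Ch_j^2,\qquad h_j:=\|v_j\|_{L^2(B_{r_1})}.
\end{equation}
In particular $h_j>0$.

\emph{Step 4.} By \eqref{EL}, the functions $v_j/h_j$ solve linear systems with uniformly bounded coefficients. By \eqref{conc} they are locally bounded in $L^2$. Along a subsequence they converge in $C^1_{loc}(\R^2)$ to some $\phi\ne0$, and $h_j\to h\ge0$. By \eqref{conc}, $\phi\in H^1(\R^2)$. Note that $a,b\to1$ and $\omega\to0$ locally uniformly.

If $h>0$, then $U+h\phi$ is a bounded solution of \eqref{GL}. It has finite potential energy and degree one, since $\phi\in L^2$ is Lipschitz and so tends to zero at infinity. If $h=0$, then $\phi$ solves the linearized equation at $U$, so $Q_U(\phi)=0$. In both cases Theorem \ref{known} and Remark \ref{L2} give $\phi=0$, a contradiction.
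\end{proof}

\section{Proofs of Theorem \ref{T2} and Theorem \ref{T3}}

We first take $m=4$. The unitary map
$$x\mapsto X=\frac1{\sqrt2}\begin{pmatrix}x_1+ix_2&-x_3+ix_4\\ x_3+ix_4&x_1-ix_2\end{pmatrix}$$
identifies $\C^4$ with the space of complex $2\times2$ matrices, and $\zeta=\det X$.

Let $p\ne0$ and $q$ be the rows of $X$. Adding to $q$ the vectors of $\C^2$ orthogonal to $p$, we obtain a complex line through $X$. These lines foliate $\{p\ne0\}$. Each can be written as $\ell=\{X_0+te:\ t\in\C\}$, where $e$ is a unit vector orthogonal to $X_0\in\cC$, and on it
\begin{equation}\label{line}
\zeta=\La t,\qquad N=|X_0|^2+|t|^2,\qquad \La:=|p| .
\end{equation}
For fixed $p$ the lines are parallel. Hence Lebesgue measure is the product of a measure on the set of lines and of the area $dt$.

On $\ell$ we put
$$P=\La^2,\qquad \kappa=\La/|X_0|\le1,\qquad y=\kappa t,\qquad r=|y|,$$
and define $\si,\ts,a$ by \eqref{weights}. Note that $P$ and $\kappa$ are constant on $\ell$, and that $U(y)=F(r)\zeta/\rho$. With $s=\rho/N$, \eqref{line} gives
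\begin{equation}\label{id}
\begin{gathered}
\La^2+r^2=\kappa^2N,\qquad \si=\frac{d^2}P,\qquad \kappa^2(1-\si)=\frac PN,\qquad \frac{\si P}N=s^2=\frac{d^2}N,\\
\frac{\kappa^2}{r^2}=\frac P{\rho^2},\qquad \frac1{d^2}-\frac1{r^2}=\frac1P .
\end{gathered}
\end{equation}

Let $\Gamma$ be the compact group generated by transposition and by the maps $X\mapsto gXh$, with $g,h\in U(2)$. Its elements are unitary and multiply $\zeta$ by a constant phase. So each $\gamma\in\Gamma$ transforms our foliation into another one for which \eqref{line} and \eqref{id} hold, after rotating $t$. At a fixed point $X\notin\cC$ the quantities $P,\kappa,r,\si,\dots$ now depend on $\gamma$, and we denote by $\av{\cdot}$ their average for the Haar measure. We write $\na_\ell$ for the gradient along the line. Finally we set
$$0<\mu\le\frac1{100},\qquad \delta=\frac\mu{24},\qquad \beta=2+\mu(2-3\kappa^2)\in[1,3].$$

\begin{lemma}\label{aver}
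At every point outside $\cC$, for every $L>0$ and every smooth $v$,
\begin{gather}
\av{\mathbf 1_{\{P<L\}}}\le\frac{2L}N,\qquad \av{\frac{\kappa^2}P}\le\frac4N,\qquad 1-2\mu s^2\le\av{\frac{\beta P}N}\le1,\label{a1}\\
\av{\beta(1+\delta\si)|\na_\ell v|^2}\le|\na v|^2-\frac14|\na'v|^2 .\label{a2}
\end{gather}
\end{lemma}

\begin{proof}
By invariance we may assume that $X=\diag(\lambda_1,\lambda_2)$ with $\lambda_1\ge\lambda_2>0$. Then $N=\lambda_1^2+\lambda_2^2$ and $\rho=\lambda_1\lambda_2$. The original foliation is invariant under right multiplications, so it suffices to consider $\gamma X=gX$ and $\gamma X=gX^T$, each with probability $1/2$.

Let $(g_1,g_2)$ be the first row of $g$. Then $\tau=|g_1|^2$ is uniform in $[0,1]$, and $\psi=\arg(g_2\bar g_1)$ is uniform and independent of $\tau$. We have $p=(\lambda_1g_1,\lambda_2g_2)$, so $P=\lambda_1^2\tau+\lambda_2^2(1-\tau)$. Up to a phase, the direction of the line through $X$ is
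$$e=\frac1{\sqrt P}\begin{pmatrix}-g_2\\ g_1\end{pmatrix}\begin{pmatrix}-\lambda_2\bar g_2&\lambda_1\bar g_1\end{pmatrix}
=\frac1{\sqrt P}\begin{pmatrix}\lambda_2(1-\tau)&-\lambda_1\sqrt{\tau(1-\tau)}\,e^{i\psi}\\ -\lambda_2\sqrt{\tau(1-\tau)}\,e^{-i\psi}&\lambda_1\tau\end{pmatrix}$$
in the first case, and the transpose of this matrix in the second.

The first bound in \eqref{a1} follows from $P\ge N\tau/2$. Since $P|X_0|^2=NP-\rho^2$, we have
$$\frac{\kappa^2}P=\frac{\lambda_1^2\tau+\lambda_2^2(1-\tau)}{\lambda_1^4\tau+\lambda_2^4(1-\tau)}\le\frac1{\lambda_1^2}\Big(1+\frac1{2\sqrt\tau}\Big),$$
which gives the second. Next, $\av P=N/2$ and $\av{P^2}=(N^2-\rho^2)/3$. By \eqref{id}, $\kappa^2P/N=P^2/N^2+\kappa^2s^2$ and $\frac12\le\av{\kappa^2}\le1$. Thus
\begin{equation}\label{gain}
\av{(2-3\kappa^2)\frac PN}=s^2\big(1-3\av{\kappa^2}\big)\in\Big[-2s^2,-\frac{s^2}2\Big],
\end{equation}
and the third bound follows.

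For \eqref{a2}, let $\xi\in\C^4$ be the gradient of the real or of the imaginary part of $v$. Its contribution to $|\na_\ell v|^2$ is $|(\xi,e)|^2$, where $(\cdot,\cdot)$ is the Hermitian product. Let $\xi_1,\dots,\xi_4$ be its components in the orthonormal basis formed by $\diag(\lambda_2,\lambda_1)/\sqrt N$, $\diag(\lambda_1,-\lambda_2)/\sqrt N$ and the two off-diagonal matrix units. The first vector spans the complex normal to the level set of $\zeta$, so the tangential part of $\xi$ is $\xi'=(\xi_2,\xi_3,\xi_4)$.

The first two components of $e$ are $\sqrt{P/N}$ and $\rho(1-2\tau)/\sqrt{PN}$. Averaging over $\psi$ and over the two cases, we get for any function $\varphi$ of $\tau$
\begin{align*}
\av{\varphi|(\xi,e)|^2}={}&\av{\varphi\frac PN}|\xi_1|^2+2s\av{\varphi(1-2\tau)}{\rm Re}(\xi_1\bar\xi_2)\\
&+\av{\varphi\si(1-2\tau)^2}|\xi_2|^2+\av{\varphi\frac{N\tau(1-\tau)}{2P}}\big(|\xi_3|^2+|\xi_4|^2\big).
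\end{align*}
We have $\av{\si(1-2\tau)^2}\le1/3$. By convexity $N^2/P\le\lambda_1^2/\tau+\lambda_2^2/(1-\tau)$, whence $\av{N\tau(1-\tau)/P}\le1/2$. Taking $\varphi=2$, and then $\varphi=2-3\kappa^2$ together with \eqref{gain}, we find
\begin{align*}
\av{2|(\xi,e)|^2}&\le|\xi_1|^2+\tfrac23|\xi'|^2,\\
\av{(2-3\kappa^2)|(\xi,e)|^2}&\le-\tfrac12s^2|\xi_1|^2+2s|\xi_1||\xi_2|+\tfrac23|\xi'|^2\le-\tfrac14s^2|\xi_1|^2+5|\xi'|^2 .
\end{align*}
Moreover $\si|(\xi,e)|^2\le2s^2|\xi_1|^2+2|\xi'|^2$ by \eqref{id}. Hence
$$\av{\beta(1+\delta\si)|(\xi,e)|^2}\le\Big(1-\frac\mu4s^2+6\delta s^2\Big)|\xi_1|^2+\Big(\frac23+5\mu+6\delta\Big)|\xi'|^2\le|\xi_1|^2+\frac34|\xi'|^2 .\qedhere$$
\end{proof}

Next we compare the terms of order zero. Given $\La_0\ge2$, let $\beta^*=\beta\,\mathbf 1_{\{\La\ge\La_0\}}$. For $v\in\C$ put
$$W=2u\cdot v+|v|^2,\qquad W_\ell=2U(y)\cdot v+|v|^2 .$$

\begin{lemma}\label{zero}
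There is $C$, independent of $\mu$ and $\La_0$, such that outside $\cC$
\begin{gather}
\av{\beta^*\kappa^2(1-F^2(r))}\ge1-f^2-\frac{C\mu}N-\frac C{N+\rho^2}-\frac{C\La_0^4}{N^2},\label{z1}\\
\av{\beta^*\kappa^2a\,W_\ell^2}\le W^2+\frac{C|v|^2}{N+\rho^2}.\label{z2}
\end{gather}
\end{lemma}

\begin{proof}
Consider a line with $\La\ge\La_0$. By \eqref{id}, $r\ge d$, and $r^2\le2d^2$ when $d\le1$. So \eqref{F} gives $|H'(\theta)|\le C\frac{d^2}{1+d^2}\theta^{-3}$ for $d\le\theta\le r$. Since $d^{-2}-r^{-2}=1/P$, we get
$$\Big|\kappa^2(1-F^2(r))-\frac PN(1-F^2(d))\Big|=\frac P{\rho^2}|H(r)-H(d)|\le\frac{Cd^2}{\rho^2(1+d^2)}=\frac C{N+\rho^2}.$$
By \eqref{a1}, $\av{\beta^*P/N}\ge1-2\mu s^2-6\La_0^4/N^2$. Also $s^2(1-F^2(d))=H(d)/N\le C/N$. These estimates and \eqref{est} prove \eqref{z1}.

In the same way, $F'(\theta)\le C\theta^{-3}$, \eqref{est} and $P\le N$ give $|F(r)-f|\le C/P$. Hence $|W_\ell-W|\le C|v|/P$. Since $\ts\ge\max\{\si,1/P\}\ge(1+d^2)/(2P)$,
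$$W_\ell^2\le(1+\ts)W^2+\frac{C|v|^2}{\ts P^2}\le(1+\ts)W^2+\frac{C|v|^2}{P(1+d^2)} .$$
By the second bound in \eqref{a1}, the last term contributes at most $C|v|^2/(N+\rho^2)$ to \eqref{z2}.

It remains to show that $\av{\beta^*\kappa^2a(1+\ts)}\le1$. We have $\frac1{26}(1+\ts)\le\frac1{13}$ and $(1-3\ts)(1+\ts)\le1-2\ts\le(1-\si)^2$. So, by \eqref{id},
$$\kappa^2a(1+\ts)\le\kappa^2\Big(\frac1{13}+\frac{12}{13}(1-\si)^2\Big)=\frac PN+\frac1{13}\kappa^2\si-\frac{12}{13}s^2 .$$
The middle expression is nonnegative on all lines, so we may replace $\beta^*$ by $\beta$. Now $\av{\kappa^2\si}=d^2\av{\kappa^2/P}\le4s^2$ and $1\le\beta\le3$. Therefore the average is at most $\av{\beta P/N}\le1$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T3} (i).}
Let $K\ge1$, let $\La_0=\La_0(\delta,K)$ be given by Proposition \ref{planar}, and let $v\in C_c^\infty(\R^8;\C)$. On a line with $\La\ge\La_0$ we apply the proposition in the variable $y=\kappa t$. We have
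$$\frac{\kappa^2}{\La^2+r^2}=\frac1N,\qquad \frac{\kappa^2}{\La^2(1+r^2)}=\frac1{|X_0|^2+\rho^2}\ge\frac1{N+\rho^2},$$
and therefore
$$0\le\int_\ell(1+\delta\si)|\na_\ell v|^2-\Big[\kappa^2(1-F^2(r))-\frac\delta N+\frac K{N+\rho^2}\Big]|v|^2+\frac{\kappa^2a}2W_\ell^2\ dt .$$
Multiply by $\beta^*$, which is constant on $\ell$. Integrate over the lines of one foliation, and then average over $\Gamma$. By \eqref{a1}, $1-2\La_0^2/N\le\av{\beta^*}\le3$. Using \eqref{a2}, Lemma \ref{zero} and \eqref{I}, we arrive at
$$0\le I_u(v)-\frac14\int|\na'v|^2+\int\Big[\frac{C_2\mu}N+\frac{C_2-K}{N+\rho^2}+\frac{C_2\La_0^4+2K\La_0^2}{N^2}\Big]|v|^2 ,$$
where $C_2\ge1$ does not depend on $\mu$, $K$ or $\La_0$. We choose $\mu$ so that $C_2\mu\le1/8$, and $K=C_2$. This fixes $\La_0$. Lemma \ref{hardy} then gives
$$I_u(v)\ge\frac18\int\frac{|v|^2}N-C\int\frac{|v|^2}{N^2},$$
which is \eqref{main}. \hfill$\Box$

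\medskip
\noindent{\bf Proof of Theorem \ref{T2}.}
Let $w_R$ minimize $E(\cdot\,;B_R)$ among the maps equal to $u$ on $\partial B_R$. Then $|w_R|\le1$. Put $v_R=w_R-u$, extended by zero. By density \eqref{main} holds for $v_R$, and its left side is nonpositive. Since $|v_R|\le2$,
$$\frac1{16}\int\frac{|v_R|^2}{|x|^2}\le C\int\frac{|v_R|^2}{|x|^4}\le\frac1{32}\int\frac{|v_R|^2}{|x|^2}+4C\int_{|x|^2<32C}\frac{dx}{|x|^4}.$$
So $\int|v_R|^2/|x|^2$ is bounded independently of $R$. By elliptic estimates $w_R\to w$ in $C^2_{loc}(\R^8)$ along a sequence $R\to\infty$. The limit is a minimizer, and Fatou's lemma gives the first part of \eqref{close}.

In particular $\int_{B_R}|w-u|^2\le CR^2$. Together with \eqref{est}, this shows that $w(Rx)\to\zeta/\rho$ in $L^2_{loc}$. If $w$ were invariant along a line, the same would hold for $\zeta/\rho$, and so for its set of discontinuities $\cC$. This is impossible, because the origin is the only singular point of $\cC$. For $n>8$ we regard $w$ as a function of the first eight variables. It is a minimizer in $\R^n$ by Fubini's theorem.

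It remains to compute the energy. Let $\chi\in C_c^\infty(\R^8)$ and $\chi_R=\chi(\cdot/R)$. Since $\frac12\Delta|w|^2=|\na w|^2-(1-|w|^2)|w|^2$,
$$\int\chi_R\Big[\frac12|\na w|^2+\frac14(1-|w|^2)^2\Big]=\int\chi_R\Big[\frac12(1-|w|^2)-\frac14(1-|w|^2)^2\Big]+O(R^6).$$
By \eqref{est} and $\int_{B_R}|w-u|\le CR^5$, we may replace $|w|$ by $F(d)$ on the right, with an error $O(R^6)$. The function $d$ is homogeneous of degree one, and $d/{\rm dist}(x,\cC)\to1$ as $x/|x|$ approaches $\cC$. A complex cone of degree two has density two. Hence
$$|\{x\in B_1:\ d<\theta\}|=(2\omega_6+o(1))\,\pi\theta^2\qquad\text{as }\theta\to0 .$$
As $1-F^2(r)\sim r^{-2}$ at infinity, it follows that
$$\int_{B_R}(1-F^2(d))=(4\pi\omega_6+o(1))R^6\log R,\qquad \int_{B_R}(1-F^2(d))^2=O(R^6).$$
We let $\chi$ approximate $\mathbf 1_{B_1}$ from above and from below, and obtain the second part of \eqref{close}. \hfill$\Box$

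\medskip
\noindent{\bf Proof of Theorem \ref{T3} (ii).}
Now $m=3$, and we work with the solution $V$ of \eqref{red} in $\R^4$. By Lemma \ref{lift}, the value of $Q_u$ on the lift of $\phi$ is $c_3\tilde Q(\phi)$, where
$$\tilde Q(\phi)=\int|\na\phi|^2-\frac{(1-f^2)|\phi|^2-2(V\cdot\phi)^2}{2|z|}\ dz .$$
Let $\chi=\chi_0(T^{-1}\log|z|)$, where $\chi_0\in C_c^\infty(1,2)$ equals $1$ on $[\frac54,\frac74]$ and $T$ is large. We differentiate \eqref{red} with respect to the two real coordinates $\zeta_j$ of $\zeta$ and multiply by $\chi^2\partial_jV$. Since $(1-f^2)V\cdot\partial_jV=-\frac14\partial_j(1-f^2)^2$, integration by parts gives
\begin{equation}\label{test}
\sum_{j=1}^2\tilde Q(\chi\,\partial_jV)=\int|\na_\zeta V|^2|\na\chi|^2-\frac18\int(1-f^2)^2\dv_\zeta\frac{\chi^2\zeta}{|z|^3}.
\end{equation}
Here $|\na\chi|\le C/(T|z|)$, and the divergence equals $2\chi^2|z|^{-3}+O(\rho^2|z|^{-5})$.

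On $S_t=\{t<|z|<2t\}$, with $t$ large, \eqref{bar} shows that $1-f^2$ is comparable to $(1+\rho^2/t)^{-1}$. Thus
$$\int_{S_t}(1-f^2)^2\ge ct^3,\qquad \int_{S_t}\rho^2(1-f^2)^2\le Ct^4\log t,\qquad \int_{S_t}|\na V|^2\le Ct^2\log t .$$
For the last bound we multiply $\frac12\Delta f^2=|\na V|^2-(1-f^2)f^2/(2|z|)$ by a cut-off function and integrate.

The support of $\chi$ is covered by $O(T)$ dyadic shells, on which $\log t\le 2T$, and $\chi=1$ on at least $cT$ of them. So the right side of \eqref{test} is at most $C-cT$. For every large $T$, therefore, $Q_u$ is negative on a function supported in $\{e^T<|x|^2/2<e^{2T}\}$. Choosing infinitely many such functions with disjoint supports, we conclude that the Morse index of $u$ is infinite. \hfill$\Box$

\end{document}
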